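\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\alt}{\operatorname{alt}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\aff}{\mathrm{aff}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\<{\langle}
\def\>{\rangle}
\def\ZZ{\mathbb Z}
\def\NN{\mathbb N}
\def\QQ{\mathbb Q}
\def\FF{\mathbb F}
\def\Qbar{\overline{\mathbb Q}_p}
\def\Zbar{\overline{\mathbb Z}_p}
\def\ca{\mathcal A}
\def\cb{\mathcal B}
\def\cc{\mathcal C}
\def\ch{\mathcal H}
\def\cm{\mathcal M}
\def\co{\mathcal O}
\def\cu{\mathcal U}
\def\cz{\mathcal Z}
\def\fv{\mathfrak v}
\def\subset{\subseteq}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title[Universal modules and integral structures]{Universal modules and integral structures of Iwahori-spherical representations}
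\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group with connected center over a local field $F$ of residue characteristic $p$. We prove that the universal spherical module of $G(F)$ with $p$-integral coefficients is free over the spherical Hecke algebra, provided that the residue field avoids a finite set depending only on the root system. It follows that a generic Iwahori-spherical $p$-adic representation has an invariant norm exactly when its Hecke module can be reduced to a module over the affine $0$-Hecke algebra. For $GL_n$, this proves the Breuil--Schneider conjecture for semistable types and Hodge--Tate weights $0, \dots, n-1$, for arbitrarily ramified $F$ with $p \ge n$ or with large residue field.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{} Let $F$ be a non-archimedean local field with ring of integers $\co$ and residue field $k$ of order $q=p^f$. Let $G$ be a split connected reductive group over $\co$ whose center is a torus. Let $K=G(\co)$ and let $I \subset K$ be an Iwahori subgroup. The Hecke algebra $\ch$ of $I$ is defined over $\ZZ$.

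In characteristic $0$, the modules of $\ch$ are equivalent to the representations of $G(F)$ generated by their $I$-fixed vectors \cite{Bo}, and the simple ones are classified in \cite{KL}. In characteristic $p$, $\ch$ becomes an affine $0$-Hecke algebra. Its simple modules are classified in \cite{O, V17, A}, and He and Nie \cite{HN} describe its Grothendieck group and its supersingular modules by means of the cocenter.

The two theories are linked by reduction modulo $p$. If $\pi$ is an Iwahori-spherical representation over $\Qbar$ and $\pi^I$ has an $\ch$-stable lattice, then $\pi^I$ reduces to a module over the $0$-Hecke algebra. To use this module in the mod $p$ representation theory of $G(F)$, one needs to know that $\pi$ itself can be reduced, that is, that $\pi$ has an invariant norm. This is the Iwahori case of an integrality question of Dat \cite{D} and Vign\'eras \cite{V08}. For generic $\pi$, a positive answer is predicted by the conjectures of Schneider--Teitelbaum \cite{ST} and Breuil--Schneider \cite{BS}.

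\subsection{} The question is governed by the universal module. For a commutative ring $R$, let $\cu_R=R[G(F)/K]$, and let $\cz_R$ be the spherical Hecke algebra, which acts on $\cu_R$ by $G(F)$-endomorphisms. For a homomorphism $\zeta: \cz_\ZZ \to R$, set $\pi_\zeta=\cu_\ZZ \otimes_{\cz_\ZZ, \zeta} R$.

The flatness of $\cu$ over $\cz$ was studied by Lazarus \cite{La}. It is known for $GL_2$ by Barthel--Livn\'e \cite{BL} and for $GL_3$ by Bella\"iche--Otwinowska \cite{BO}. In higher rank, Grosse-Kl\"onne \cite{GK} gave a freeness criterion, which also allows algebraic weights. He verified it for $F=\QQ_p$ when $p$ is large compared with the Coxeter number and the weight. Global methods give invariant norms on discrete series \cite{So} and, for $GL_n$, on representations that come from automorphic components of local deformation rings \cite{CEG, P}. We know of no earlier result that covers all $\zeta$ for a simple group of rank at least $3$ over a ramified extension of $\QQ_p$.

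\subsection{} Let $r$ be the semisimple rank of $G$, and let $c$ be the largest coefficient of a simple root in a positive root. Our hypothesis is
\[\tag{$*$} r \le 1 \qquad \text{or} \qquad p^{\lceil f/(r(r-1)) \rceil} \ge c(r-1)+2. \]
It holds if $p \ge c(r-1)+2$, and also if $q \ge (c(r-1)+2)^{r(r-1)}$. So it excludes only finitely many residue fields. It puts no restriction on the ramification or the characteristic of $F$. Let $W$ be the Weyl group.

\begin{thm}\label{free}
Assume $(*)$, and let $R$ be a $\ZZ_{(p)}$-algebra. Then $\cu_R$ is a free $\cz_R$-module. It has a basis that contains a basis of $\cu_R^I$, and $\cu_R^I$ has rank $\sharp W$.
\end{thm}

In particular, if $\zeta$ takes values in $\Zbar$, then the spherical vector generates a free $\Zbar$-lattice in the corresponding representation over $\Qbar$. This is the conjecture of \cite{ST} for the trivial weight.

\subsection{} The center of $\ch$ is canonically isomorphic to $\cz$; see \S\ref{center}. We obtain the following integrality criterion.

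\begin{thm}\label{integral}
Assume $(*)$. Let $\pi$ be a smooth representation of $G(F)$ of finite length over $\Qbar$, generated by $\pi^I$. Suppose that the center of $\ch$ acts on $\pi^I$ by a character $\zeta$, and that every irreducible subrepresentation of $\pi$ is generic. Then the following are equivalent:

(1) $\pi$ has a $G(F)$-invariant norm.

(2) $\pi^I$ has an $\ch_\ZZ$-stable $\Zbar$-lattice.

(3) $\zeta(\cz_\ZZ) \subset \Zbar$.
\end{thm}

The theorem applies to every irreducible generic Iwahori-spherical representation. For $GL_n$ it also applies to the standard modules, and gives

\begin{cor}\label{BSconj}
Let $F$ be a finite extension of $\QQ_p$ with $p \ge n$ or $q \ge n^{(n-1)(n-2)}$. The Breuil--Schneider conjecture for $GL_n(F)$ holds for every Weil--Deligne representation with trivial action of inertia and arbitrary monodromy, when the Hodge--Tate weights are $0, \dots, n-1$ at each embedding.
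\end{cor}

The reductions of our lattices contain the reductions of their Hecke modules. In the supersingular case, every supersingular character of the affine $0$-Hecke algebra occurs in them, with a multiplicity given in Proposition \ref{factors}.

\subsection{} The main new ingredient concerns the unipotent radical $N$ of a Borel subgroup. For a set $D$ of simple roots with Levi subgroup $L_D$, there is a projection $N(\co) \to (N \cap L_D)(\co)$.

\begin{thm}\label{coh}
Assume $(*)$. For every $b \ge 0$, the space $H^b(N(\co), \FF_p)$ is spanned by the classes inflated from the groups $(N \cap L_D)(\co)$ with $\sharp D \le b$.
\end{thm}

One may compare this with Kostant's theorem. In characteristic $0$, the group $H^b(\mathrm{Lie}\, N)$ has a basis indexed by the elements of length $b$ in $W$, and such an element involves at most $b$ simple reflections. For ramified $F$ the cohomology of $N(\co)$ is much larger, and we do not compute it. We show instead that a class of smallest degree violating the theorem would be a highest weight vector for every simple root. Its weight would then be both dominant and negative.

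The filtration of $\cu$ by distance in the building goes back to \cite{BL, BO}. The passage to a Koszul complex for $N(\co)$, and the idea of testing it on cohomology, follow the strategy of \cite{GK}. There the input for $\QQ_p$ is a mod $p$ form of Kostant's theorem.

We do not prove the Breuil--Schneider conjecture in general. Other Hodge--Tate weights and nontrivial inertial types are not treated, and we do not know whether Theorems \ref{free} and \ref{integral} hold without $(*)$.

\subsection{} Section 1 fixes the notation and recalls the Hecke algebras. Theorem \ref{coh} is proved in section 2, and Theorem \ref{free} in section 3. Section 4 deals with invariant norms. In section 5 we reduce the lattices modulo $p$ and describe the resulting modules over the affine $0$-Hecke algebra.

\section{Preliminary}

\subsection{} Let $B=TN$ be a Borel subgroup of $G$ with opposite $B^-$. We take $I$ to be the preimage of $B(k)$ in $K$. Let $\Phi$ be the root system, $\Phi^+$ the set of roots of $N$, and $\rho$ their half sum. The simple roots are $\alpha_i$, indexed by a set $\Delta$ with $r$ elements. We write $U_\beta$ for the root subgroup of $\beta$, and $\ell$ for the length function.

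Let $X$ be the cocharacter lattice of $T$, $X^+$ the monoid of dominant cocharacters, and $X_0$ the group of central ones. As the center is a torus, we can choose $\omega_i \in X$ with $\<\alpha_j, \omega_i\>=\delta_{ij}$. Then
\[ X^+=X_0 \oplus \bigoplus_{i \in \Delta} \NN \omega_i. \]
For $D \subset \Delta$, set $\omega_D=\sum_{i \in D} \omega_i$. The center of the standard Levi subgroup $L_D$ is again a torus, and $(*)$ for $G$ implies $(*)$ for $L_D$.

Fix a uniformizer $\varpi$. For $\lambda \in X$, set $t^\lambda=\lambda(\varpi)$ and
\[ N_\lambda=t^\lambda N(\co) t^{-\lambda}=\prod_{\beta \in \Phi^+} U_\beta(\varpi^{\<\beta, \lambda\>} \co). \]
Thus $N_0=N(\co)$, and $N_{\lambda+\mu} \subset N_\lambda$ for $\mu \in X^+$.

\subsection{}\label{spherical} For a set $Y$, we view $R[Y]$ as the module of finitely supported functions on $Y$. The algebra $\cz_R$ acts on $\cu_R$ by right convolution. It has a basis consisting of the characteristic functions $\tau_\mu$ of $K t^\mu K$, for $\mu \in X^+$, and
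\[\tag{a} \tau_\lambda \tau_\mu \in \tau_{\lambda+\mu}+\sum_{\nu<\lambda+\mu} \NN \tau_\nu \]
for the dominance order; see \cite[\S 2]{Gr}. Hence $\cz_R$ is the polynomial ring over $R[X_0]$ in the $\tau_{\omega_i}$.

\subsection{}\label{center} The algebra $\ch_R$ has a basis $\{T_x; x \in X \rtimes W\}$, subject to the braid relations and to $(T_s+1)(T_s-q)=0$ for $s$ in the set $S_\aff$ of affine simple reflections. Let $\ch_W$ be the span of the $T_w$ for $w \in W$.

Over $\Qbar$ we use the Bernstein presentation \cite{Lu}. It provides a commutative subalgebra $\ca \cong \Qbar[X]$ with basis $\{\theta_\lambda\}$, such that $\ch=\ca \otimes \ch_W=\ch_W \otimes \ca$. If $s \in W$ is a simple reflection, then $T_s$ commutes with the $s$-invariant elements of $\ca$. The center of $\ch$ is $\ca^W$.

The elements
\[ z_\mu=q^{\<\rho, \mu\>} \sum_{\nu \in W \mu} \theta_\nu, \qquad \mu \in X^+, \]
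lie in $\ch_\ZZ$ and form a basis of its center \cite{V06}. The map $z \mapsto z * 1_K$ is inverse to the Satake isomorphism. By the triangularity of the latter \cite[\S 3]{Gr}, the elements $z_\mu * 1_K$ form a $\ZZ$-basis of $\cz_\ZZ$. We use this map to identify the center of $\ch_\ZZ$ with $\cz_\ZZ$. The two resulting actions of $\cz$ on $\cu^I$ agree.

\section{Cohomology of $N_0$}

\subsection{}\label{retract} Let $\FF$ be an algebraic closure of $\FF_p$. In this section, $H^b(-)$ denotes continuous cohomology with coefficients in $\FF$.

For $i \in \Delta$, let $d_i: N_0 \to N_0$ be the projection onto $N_0 \cap L_{\Delta \smallsetminus \{i\}}$. It is the identity on $U_\beta(\co)$ if $\<\beta, \omega_i\>=0$, and it is trivial on $U_\beta(\co)$ otherwise. The $d_i$ are commuting idempotent endomorphisms, and they commute with conjugation by $T(\co)$. Therefore
\[ H^b(N_0)=\bigoplus_{D \subset \Delta} H^b_D, \]
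where $H^b_D$ is the subspace on which $d_i^*=0$ for $i \in D$ and $d_i^*=1$ for $i \notin D$.

The product of the $d_i$ for $i \notin D$ is the projection onto $N_0 \cap L_D$. So inflation identifies the space $H^b_D$ for $L_D$ with the space $H^b_D$ for $G$. Theorem \ref{coh} is thus equivalent to

\begin{prop}\label{essential}
Assume $(*)$. Then $H^b_D=0$ for $b<\sharp D$.
\end{prop}

\subsection{} We need two lemmas. For $j \in \Delta$, set $L_j=L_{\{j\}}$ and $U_j=U_{\alpha_j}$. Let $V_j$ be the group of $\co$-points of the unipotent radical of $L_j B$. Then $N_0=V_j \rtimes U_j(\co)$, and $H^b(V_j)$ is a smooth representation of $L_j(\co)$.

\begin{lem}\label{restrict}
Suppose that $H^b_\Delta \neq 0$, and that $H^a_\Delta=H^a_{\Delta \smallsetminus \{j\}}=0$ for all $a<b$. Then the restriction map $H^b_\Delta \to H^b(V_j)^{U_j(\co)}$ is injective.
\end{lem}

\begin{proof}
For $i \neq j$, the endomorphism $d_i$ preserves $V_j$ and is the identity on $U_j(\co)$. Hence the idempotent $\epsilon=\prod_{i \neq j}(1-d_i^*)$ acts on the Hochschild--Serre spectral sequence. Its image is a spectral sequence
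\[ H^m\bigl(U_j(\co), \epsilon H^a(V_j)\bigr) \Longrightarrow \epsilon H^{m+a}(N_0)=H^{m+a}_\Delta \oplus H^{m+a}_{\Delta \smallsetminus \{j\}}. \]
Let $a_0$ be minimal with $\epsilon H^{a_0}(V_j) \neq 0$. The abutment vanishes in degrees less than $a_0$. In degree $a_0$, restriction identifies it with $(\epsilon H^{a_0}(V_j))^{U_j(\co)}$, which is nonzero because $U_j(\co)$ is a pro-$p$ group. By hypothesis, the first nonzero degree of the abutment is $b$. So $a_0=b$, and the lemma follows.
\end{proof}

Define the level of a root $\beta \in \Phi^+ \smallsetminus \{\alpha_j\}$ to be $\sum_{i \neq j} \<\beta, \omega_i\>$. The root spaces of level $l$ span an algebraic representation $\fv_l$ of $L_j$. For an embedding $\iota: k \to \FF$, we have the representation $\fv_{l, \iota}=\fv_l(k) \otimes_{k, \iota} \FF$ of $L_j(k)$.

\begin{lem}\label{tensor}
Let $b \ge 1$, and let $\sigma$ be an irreducible subquotient of the $L_j(\co)$-module $H^b(V_j)$. Then $\sigma$ is a composition factor of a tensor product of at least one and at most $b$ modules of the form $\fv_{l, \iota}^*$.
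\end{lem}

\begin{proof}
Let $Q_n$ be the group of $\co/\varpi^n$-points of the unipotent radical of $L_j B$. As $H^b(V_j)=\varinjlim H^b(Q_n)$, the module $\sigma$ is a subquotient of $H^b(Q_n)$ for some $n$.

The level defines an $L_j(\co)$-stable central series of $Q_n$ with quotients $\fv_l(\co/\varpi^n)$; see \cite[XXVI, 2.1]{SGA}. We refine it by the powers of $\varpi$. This gives a stable central series whose quotients $Y_1, \dots, Y_m$ are each isomorphic to some $\fv_l(k)$. By the spectral sequences of the successive central extensions, $\sigma$ is a composition factor of some
\[ H^{b_1}(Y_1) \otimes \cdots \otimes H^{b_m}(Y_m), \qquad b_1+\cdots+b_m=b. \]

Let $Y=\fv_l(k)$. This is an elementary abelian $p$-group, so $H^*(Y, \FF_p)$ is generated by $H^1(Y, \FF_p)$ and its image under the Bockstein map. Hence for $a \ge 1$, the module $H^a(Y)$ is a quotient of a sum of tensor powers $H^1(Y)^{\otimes a'}$ with $1 \le a' \le a$. Finally, $H^1(Y)=\Hom_{\FF_p}(Y, \FF)=\bigoplus_\iota \fv_{l, \iota}^*$.
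\end{proof}

\subsection{} We turn to the proof of Proposition \ref{essential}, which is by induction on $r$. By \S\ref{retract}, we may assume the statement for $D \neq \Delta$. Suppose that it fails for $D=\Delta$, and let $b<r$ be minimal with $H^b_\Delta \neq 0$. Since $H^0(N_0)=H^0_\emptyset$, we have $b \ge 1$ and $r \ge 2$. The hypotheses of Lemma \ref{restrict} hold for every $j$, because $a<b$ implies $a<r-1$.

Lift $T(k)$ to $T(\co)$ by Teichm\"uller representatives. Choose a nonzero eigenvector $v \in H^b_\Delta$ for $T(k)$, and let $\chi$ be its character. By Lemma \ref{restrict}, the restriction of $v$ to $V_j$ is nonzero and fixed by $U_j(\co)$. Let $\sigma_j$ be an irreducible quotient of the $L_j(\co)$-module that it generates. By Lemma \ref{tensor}, we obtain

(a) For every $j \in \Delta$, there is a tensor product $E_j$ of at least one and at most $r-1$ modules $\fv_{l, \iota}^*$, and a composition factor $\sigma_j$ of $E_j$, such that $\chi$ occurs in $\sigma_j^{U_j(k)}$.

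The $f$ embeddings of $k$ form a single cycle under Frobenius. At most $r(r-1)$ of them appear in the $E_j$, taken over all $j$. So, in going around the cycle, there is a step of length at least
\[ g=\lceil f/(r(r-1)) \rceil \]
from one embedding that appears to the next one. Let $\iota_0$ be the embedding at the end of this step. Then every embedding that appears has the form $\iota_0^{p^s}$ with $0 \le s \le f-g$.

We use $\iota_0$ to regard $k$ as a subfield of $\FF$. Then $E_j$ is the restriction to $L_j(k)$ of an algebraic representation of $L_j$ over $\FF$, namely a tensor product of Frobenius twists of the $\fv_l^*$. Each weight of this representation has the form
\[ \nu=-\sum_{m=1}^{b'} p^{s_m} \beta_m, \]
where $1 \le b' \le r-1$, $0 \le s_m \le f-g$ and $\beta_m \in \Phi^+ \smallsetminus \{\alpha_j\}$.

The coefficients of $\beta_m$ lie between $0$ and $c$. We also have $|\<\beta_m, \alpha_j^\vee\>| \le c$, since $\beta_m$ and $\beta_m-\<\beta_m, \alpha_j^\vee\> \alpha_j$ are both positive roots. By $(*)$,
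\[ c(r-1) p^{f-g} \le (p^g-2) p^{f-g} \le q-2. \]
This shows that

(b) Every weight $\nu$ of $E_j$ is nonzero, satisfies $|\<\nu, \alpha_j^\vee\>| \le q-2$, and has the form $-\sum_i a_i \alpha_i$ with $0 \le a_i \le q-2$.

An irreducible algebraic representation of $SL_2$ with highest weight at most $q-1$ remains irreducible on $SL_2(k)$. Moreover, the fixed space of the upper unipotent subgroup of $SL_2(k)$ is the highest weight line \cite{St63}. By (b), this applies to all the algebraic composition factors of $E_j$. Hence $\sigma_j$ is the restriction of one of them. If $\nu_j$ is its highest weight, then (a) gives
\[ \<\nu_j, \alpha_j^\vee\> \ge 0 \qquad \text{and} \qquad \chi=\nu_j|_{T(k)}. \]

Write $\nu_j=-\sum_i a_{ij} \alpha_i$. Then $\chi(\omega_i(x))=x^{-a_{ij}}$ for $x \in k^\times$. As $0 \le a_{ij} \le q-2$, the integer $a_{ij}$ is determined by $\chi$ and does not depend on $j$. So all the $\nu_j$ are equal to a single weight $\nu$. This weight is dominant, and $-\nu$ is a nonempty sum of simple roots. That is impossible. Proposition \ref{essential} and Theorem \ref{coh} are proved.

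\begin{rmk}
Some hypothesis is needed in Theorem \ref{coh}. For $GSp_4$ and $q=2$, the abelianization of $N(k)$ has order $8$. It gives a class in $H^1(N_0)$ that is not a sum of classes inflated from the two simple root groups.
\end{rmk}

\section{The universal module}

In this section we assume $(*)$.

\subsection{} For $J \subset \Delta$, let $\cc_J$ be the cochain complex with
\[ \cc_J^a=\bigoplus_{S \subset J,\ \sharp S=a} \FF[N_0/N_{\omega_S}]. \]
The differential is the sum, with the Koszul signs, of the pullbacks along the maps $N_0/N_{\omega_S+\omega_j} \to N_0/N_{\omega_S}$ for $j \in J \smallsetminus S$. This is a complex of smooth representations of $N_0$.

\begin{lem}\label{koszul}
The complex $\cc_J$ is exact in degrees less than $\sharp J$.
\end{lem}

\begin{proof}
We compute the hypercohomology $\mathbb H^*(N_0, \cc_J)$. By Shapiro's lemma, $H^b(N_0, \FF[N_0/N_{\omega_S}])=H^b(N_{\omega_S})$, and pullback corresponds to restriction. We identify $N_{\omega_S}$ with $N_0$ by conjugation by $t^{\omega_S}$. The restriction from $N_{\omega_S}$ to $N_{\omega_S+\omega_j}$ then becomes $\varphi_j^*$, where $\varphi_j: N_0 \to N_0$ is conjugation by $t^{\omega_j}$. So in the spectral sequence
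\[ E_1^{a, b}=H^b(N_0, \cc_J^a) \Longrightarrow \mathbb H^{a+b}(N_0, \cc_J), \]
the row $E_1^{*, b}$ is the Koszul complex of the commuting operators $\varphi_j^*$, $j \in J$, on $H^b(N_0)$.

The map $\varphi_j$ commutes with every $d_i$, and $d_j \varphi_j=d_j$. Hence $\varphi_j^*$ preserves each $H^b_D$, and it is the identity on $H^b_D$ if $j \notin D$. It follows that the Koszul complex of $H^b_D$ is acyclic unless $J \subset D$. If $J \subset D$ and $b<\sharp J$, then $H^b_D=0$ by Proposition \ref{essential}. Thus $E_2^{a, b}=0$ for $b<\sharp J$, and $\mathbb H^a(N_0, \cc_J)=0$ for $a<\sharp J$.

On the other hand, let $a$ be minimal with $H^a(\cc_J) \neq 0$. Then $\mathbb H^a(N_0, \cc_J)=H^a(\cc_J)^{N_0}$, which is nonzero since $N_0$ is pro-$p$. Hence $a \ge \sharp J$.
\end{proof}

\subsection{} Set
\[ \cm_R=\bigoplus_{\lambda \in X^+} R[N_0/N_\lambda]. \]
We make $\cm_R$ a graded module over the monoid algebra $R[X^+]$. The basis element $x^\mu$ acts by pullback along $N_0/N_{\lambda+\mu} \to N_0/N_\lambda$.

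\begin{prop}\label{graded}
The module $\cm_{\ZZ_{(p)}}$ is free over $\ZZ_{(p)}[X^+]$, with a basis of homogeneous elements.
\end{prop}

\begin{proof}
Let $\cm'_R$ be the sum of the components of degree $\lambda \in \bigoplus_i \NN \omega_i$. Then $\cm_R=R[X_0] \otimes \cm'_R$. So it suffices to treat $\cm'_R$ as a module over the polynomial ring in the variables $x^{\omega_i}$.

Consider the Koszul complex of these variables on $\cm'_\FF$, in a fixed degree $\lambda$. Let $J=\{i; \<\alpha_i, \lambda\>>0\}$ and $\nu=\lambda-\omega_J$. The terms are the spaces $\FF[N_0/N_{\nu+\omega_S}]$ for $S \subset J$, placed in homological degree $\sharp J-\sharp S$. We split $N_0$ into cosets of $N_\nu$ and conjugate by $t^{-\nu}$. This identifies the complex with a direct sum of copies of $\cc_J$. By Lemma \ref{koszul}, it has no homology in positive degrees.

The same is then true over $\FF_p$. Therefore the graded module $\cm'_{\FF_p}$ is free, with a homogeneous basis. We lift this basis to homogeneous elements of $\cm'_{\ZZ_{(p)}}$. The lifts define a map from a free graded module to $\cm'_{\ZZ_{(p)}}$. In each degree, it is a map between free $\ZZ_{(p)}$-modules of finite rank that is bijective modulo $p$. So it is bijective.
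\end{proof}

\subsection{}\label{cells} Next we decompose $G(F)/K$ into $I$-orbits. For $w \in W$, choose a representative $\dot w \in K$, and set $D(w)=\{i \in \Delta; w \alpha_i<0\}$. Let $W_\lambda$ be the stabilizer of $\lambda \in X^+$. Then $w$ is the shortest element of $w W_\lambda$ if and only if $\lambda \in \omega_{D(w)}+X^+$. Hence the $I$-orbits are the cells
\[ C(w, \lambda)=I \dot w t^\lambda K/K, \qquad w \in W, \quad \lambda \in \omega_{D(w)}+X^+. \]

Let $N^w=N(F) \cap \dot w^{-1} I \dot w$. It is the product of the groups $U_\beta(\co)$ for $\beta \in \Phi^+$ with $w \beta>0$, and the groups $U_\beta(\varpi \co)$ for $\beta \in \Phi^+$ with $w \beta<0$. If $\lambda \in \omega_{D(w)}+X^+$, then $w$ sends every positive root orthogonal to $\lambda$ to a positive root. So $N_\lambda \subset N^w$.

By the Iwahori factorization, $\dot w^{-1} I \dot w$ is the product of $N^w$ and a subgroup of $B^-(\co)$. The latter fixes the point $t^\lambda K$. We therefore have a bijection
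\[\tag{a} N^w/N_\lambda \longrightarrow C(w, \lambda), \qquad n \mapsto \dot w n t^\lambda K. \]
It identifies $\cu_R$, as an $R$-module, with $\bigoplus_{w \in W} \cm^w_R$, where
\[ \cm^w_R=\bigoplus_{\lambda \in \omega_{D(w)}+X^+} R[N^w/N_\lambda]. \]
We let $x^\mu$ act on $\cm^w_R$ by pullback, as before. Splitting $N^w$ into cosets of $N_{\omega_{D(w)}}$, we see that

(b) $\cm^w_R$ is a direct sum of copies of $\cm_R$, with the grading shifted by $\omega_{D(w)}$.

Define the height of $C(w, \lambda)$ to be the pair $(\<2 \rho, \lambda\>, -\ell(w))$. The set of heights is well ordered by the lexicographic order.

\begin{lem}\label{leading}
Let $u \in \cu_R$ be supported on $C(w, \lambda)$, and let $\mu \in X^+$. Then $\tau_\mu u-x^\mu u$ is supported on cells of smaller height than $C(w, \lambda+\mu)$.
\end{lem}

\begin{proof}
By \S\ref{spherical}(a), the function $\tau_\mu u$ is supported on the sets $K t^\nu K/K$ with $\nu \le \lambda+\mu$. If $\nu<\lambda+\mu$, then $\<2 \rho, \nu\><\<2 \rho, \lambda+\mu\>$. So we need only consider $\nu=\lambda+\mu$.

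Let $y=h t^{\lambda+\mu} K$ with $h \in K$. The coefficient of $\tau_{\lambda+\mu}$ in $\tau_\lambda \tau_\mu$ is $1$. This means that exactly one point $y' \in K t^\lambda K/K$ has $y$ in relative position $\mu$ from it. The point $y'=h t^\lambda K$ has this property. Hence
\[ (\tau_\mu u)(h t^{\lambda+\mu} K)=u(h t^\lambda K). \]
On a cell $C(w', \lambda+\mu)$, this function vanishes unless $w' \in w W_\lambda$. In that case, either $\ell(w')>\ell(w)$ and the cell has smaller height, or $w'=w$. For $w'=w$, we take $h=\dot w n$ with $n \in N^w$, and find that $\tau_\mu u$ agrees with $x^\mu u$ on $C(w, \lambda+\mu)$.
\end{proof}

\subsection{} We can now prove Theorem \ref{free}. By base change, we may take $R=\ZZ_{(p)}$.

By Proposition \ref{graded} and \S\ref{cells}(b), each $\cm^w_R$ has a homogeneous basis over $R[X^+]$. Its generators of lowest degree may be replaced by any $R$-basis of $R[N^w/N_{\omega_{D(w)}}]$. So we may assume that one of them is the characteristic function $u_w$ of the cell $C(w, \omega_{D(w)})$. Let $\cb$ be the union of these bases over $w \in W$.

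The elements $x^\mu u$, for $\mu \in X^+$ and $u \in \cb$, form an $R$-basis of $\cu_R$, and each of them is supported on a single cell. By Lemma \ref{leading} and induction on the height, the elements $\tau_\mu u$ also form an $R$-basis. As the $\tau_\mu$ form a basis of $\cz_R$, the set $\cb$ is a $\cz_R$-basis of $\cu_R$.

The elements $x^\mu u_w$ are the characteristic functions of all the cells, so they form an $R$-basis of $\cu_R^I$. The elements $\tau_\mu u_w$ are $I$-invariant. The same induction shows that $\{u_w; w \in W\}$ is a $\cz_R$-basis of $\cu_R^I$. This completes the proof.

\section{Invariant norms}

\subsection{} In this section $\ch$ and $\cz$ have coefficients in $\Qbar$. Let $e^+$ and $e^-$ be the idempotents of $\ch_W$ attached to the characters $T_s \mapsto q$ and $T_s \mapsto -1$. Then $\cu^I=\ch e^+$. Since taking $I$-invariants is exact in characteristic $0$, we have $\pi_\zeta^I=\ch e^+ \otimes_{\cz, \zeta} \Qbar$ for every character $\zeta$ of $\cz$.

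The next lemma is a form of the familiar fact that $\pi_\zeta$ has generic socle. We include a proof.

\begin{lem}\label{duality}
Let $M$ be an $\ch$-module on which $\cz$ acts by $\zeta$. Then there is an isomorphism $\Hom_\ch(M, \pi_\zeta^I) \cong (e^- M)^*$, functorial in $M$.
\end{lem}

\begin{proof}
The maps $a \mapsto a e^+$ and $a \mapsto e^- a$ identify $\ca$ with $\ch e^+$ and with $e^- \ch$. Suppose that $a \in \ca$ is invariant under a simple reflection $s$. Then
\[ q e^- a e^+=e^- a T_s e^+=e^- T_s a e^+=-e^- a e^+, \]
so $e^- a e^+=0$. Applying this to $a+s(a)$, we get $e^- s(a) e^+=-e^- a e^+$ for every $a \in \ca$. Hence $e^- a e^+=e^- \alt(a) e^+$, where $\alt=\frac{1}{\sharp W} \sum_{w} \sgn(w) w$.

The dual group of $G$ has simply connected derived group. Therefore $\ca$ is free over $\cz=\ca^W$, the module $\alt(\ca)$ is free of rank one, and the pairing
\[ \ca \times \ca \to \alt(\ca), \qquad (a, a') \mapsto \alt(a a'), \]
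is perfect; see \cite{St75} and \cite[\S 1]{KL}.

The $\cz$-module $e^- \ch e^+$ is torsion-free. It is nonzero, since both $e^+$ and $e^-$ act nontrivially on an irreducible principal series module. So the surjection $\alt(\ca) \to e^- \ch e^+$ is an isomorphism. It follows that multiplication
\[ e^- \ch \times \ch e^+ \to e^- \ch e^+ \cong \cz \]
is a perfect pairing of free $\cz$-modules of finite rank.

Specializing at $\zeta$, we find that $\pi_\zeta^I$ is the dual of the right module $e^- \ch \otimes_{\cz, \zeta} \Qbar$. Hence $\Hom_\ch(M, \pi_\zeta^I)=(e^- \ch \otimes_\ch M)^*=(e^- M)^*$.
\end{proof}

\subsection{} Here is the proof of Theorem \ref{integral}.

(1) $\Rightarrow$ (2). Each $T_x$ acts on $\pi^I$ by a finite sum of elements of $G(F)$, so it does not increase the norm. As $\ch_\ZZ$ is finitely generated, its action on a basis of $\pi^I$ is defined over a finite extension $E$ of $\QQ_p$. The unit ball in the $E$-span of this basis is a stable lattice, and we extend scalars to $\Zbar$.

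(2) $\Rightarrow$ (3). By \S\ref{center}, the ring $\cz_\ZZ$ acts through $\ch_\ZZ$. So the scalars $\zeta(\cz_\ZZ)$ preserve a nonzero lattice.

(3) $\Rightarrow$ (1). By Theorem \ref{free}, the $\Zbar$-module $\cu_\ZZ \otimes_{\cz_\ZZ, \zeta} \Zbar$ is free. It is therefore the unit ball of a $G(F)$-invariant norm on $\pi_\zeta$. It remains to embed $\pi$ into a finite sum of copies of $\pi_\zeta$.

Let $M=\pi^I$, and let $M'$ be the intersection of the kernels of all the homomorphisms $M \to \pi_\zeta^I$. By Lemma \ref{duality}, the restriction map $(e^- M)^* \to (e^- M')^*$ is zero. Thus $e^- M'=0$.

We use two known facts. The functor of $I$-invariants is an equivalence from the representations generated by their $I$-fixed vectors to the $\ch$-modules, and this class of representations is closed under subquotients \cite{Bo}. An irreducible representation $\pi'$ in this class is generic if and only if $e^- \pi'^I \neq 0$; see \cite{BM, CS}.

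If $M' \neq 0$, then a simple submodule of $M'$ corresponds to an irreducible subrepresentation of $\pi$ that is not generic. This is excluded, so $M'=0$. Hence $M$ embeds into a finite sum of copies of $\pi_\zeta^I$, and the equivalence gives the required embedding of $\pi$.

\subsection{} We deduce Corollary \ref{BSconj}. For $G=GL_n$, we have $r=n-1$ and $c=1$, so $(*)$ holds under the hypothesis of the corollary.

For the given weights, the algebraic representation in \cite[Conjecture 4.3]{BS} is trivial. The smooth representation $\pi$ is the standard module attached to the Weil--Deligne representation. The conjecture says that $\pi$ has an invariant norm if and only if the associated $(\varphi, N)$-module has a weakly admissible filtration with these weights. The ``only if'' part is a theorem of Hu \cite{Hu}.

Since inertia acts trivially, $\pi$ is induced from a product of unramified twists of Steinberg representations. So it is generated by $\pi^I$, and $\cz$ acts on $\pi^I$ by a character $\zeta$. The unique irreducible subrepresentation of $\pi$ is generic \cite{JS}. Thus Theorem \ref{integral} applies to $\pi$.

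Let $\tau_i$ be the Hecke operator of $(1^i, 0^{n-i})$. Then $\cz_\ZZ=\ZZ[\tau_1, \dots, \tau_{n-1}, \tau_n^{\pm 1}]$. In the normalization where the weights are $0, \dots, n-1$, the Frobenius eigenvalues $a_1, \dots, a_n$ are the roots of
\[ \sum_{i=0}^n (-1)^i q^{i(i-1)/2} \zeta(\tau_i) Y^{n-i}. \]
Normalize the valuation by $\val(q)=1$, and order the roots by increasing valuation. By the theory of Newton polygons, $\zeta(\cz_\ZZ) \subset \Zbar$ if and only if
\[\tag{a} \val(a_1 \cdots a_i) \ge i(i-1)/2 \quad \text{for } 1 \le i \le n, \text{ with equality for } i=n. \]
Condition (a) says that the Newton polygon lies above the Hodge polygon and has the same endpoints. It holds whenever a weakly admissible filtration exists. Theorem \ref{integral} then gives the invariant norm.

\section{Representations of the affine $0$-Hecke algebra}

\subsection{} We keep the assumption $(*)$. For a homomorphism $\zeta: \cz_\ZZ \to \FF$, set
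\[ M_\zeta=\cu_\ZZ^I \otimes_{\cz_\ZZ, \zeta} \FF. \]
This is a module over the affine $0$-Hecke algebra $\ch_\FF$. As $\cz_\ZZ$ is a polynomial ring over a Laurent polynomial ring, $\zeta$ has a lift $\tilde \zeta: \cz_\ZZ \to \Zbar$.

\begin{prop}\label{reduction}
The representation $\pi_\zeta$ is the reduction of the free lattice $\pi_{\tilde \zeta}$. The module $M_\zeta$ is the reduction of $\pi_{\tilde \zeta}^I$. It has dimension $\sharp W$, and the map $M_\zeta \to \pi_\zeta^I$ is injective.
\end{prop}

\begin{proof}
By Theorem \ref{free}, $\pi_{\tilde \zeta}$ is free over $\Zbar$, and the image of $\cu^I$ spans a direct summand of rank $\sharp W$. After inverting $p$, this summand becomes the full space of $I$-invariants. So it equals $\pi_{\tilde \zeta}^I$. The statements follow by reduction.
\end{proof}

\subsection{} Finally we decompose $M_\zeta$ in the supersingular case. Suppose that $\Phi$ is irreducible. Let $\ch_\aff \subset \ch_\FF$ be the subalgebra generated by the $T_s$ for $s \in S_\aff$. For $\Gamma \subset S_\aff$, let $\chi_\Gamma$ be the character of $\ch_\aff$ that sends $T_s$ to $-1$ if $s \in \Gamma$, and to $0$ otherwise.

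We call $\zeta$ supersingular if $\zeta(z_\mu)=0$ for all $\mu \in X^+ \smallsetminus X_0$. For such $\zeta$, every simple $\ch_\FF$-module with central character $\zeta$ restricts to a sum of characters $\chi_\Gamma$ with $\emptyset \neq \Gamma \neq S_\aff$. See \cite[Theorem 5.14]{O}, \cite[Theorem 6.18]{V17} and \cite[\S 5]{HN}. These $\chi_\Gamma$ are the supersingular characters.

For $s \in S_\aff$, let $\alpha_s$ be the vector part of the corresponding affine simple root. For $w \in W$, set $\Gamma(w)=\{s \in S_\aff; w \alpha_s<0\}$.

\begin{prop}\label{factors}
Let $\zeta$ be supersingular. The composition factors of $M_\zeta$ over $\ch_\aff$ are the characters $\chi_{\Gamma(w)}$ for $w \in W$, counted with multiplicity. Every supersingular character occurs among them.
\end{prop}

\begin{proof}
Let $\Gamma \subsetneq S_\aff$. It generates a finite group $W_\Gamma$, with longest element $w_\Gamma$. The sign idempotent
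\[ e_\Gamma=\Bigl(\sum_{x \in W_\Gamma} q^{\ell(x)}\Bigr)^{-1} \sum_{x \in W_\Gamma} (-1)^{\ell(x)} q^{\ell(w_\Gamma)-\ell(x)} T_x \]
lies in $\ch_{\ZZ_{(p)}}$ and reduces to $(-1)^{\ell(w_\Gamma)} T_{w_\Gamma}$. So its rank on $M_\zeta$ is the number of composition factors $\chi_{\Gamma'}$ with $\Gamma' \supseteq \Gamma$.

The module $e_\Gamma \cu^I_{\ZZ_{(p)}}$ is finitely generated and projective over the domain $\cz_{\ZZ_{(p)}}$. Hence this rank may be computed at a generic complex character of $\cz$, that is, on a principal series module $\ch \otimes_\ca \xi$. The trace of $e_\Gamma$ on such a module is an integer that varies continuously with the real parameter $q>0$. At $q=1$, the module is induced from the normal subgroup $X$ of $X \rtimes W$. Since $W_\Gamma \cap X=1$, its restriction to $W_\Gamma$ is a multiple of the regular representation. The rank is therefore $\sharp W/\sharp W_\Gamma$.

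The roots $\alpha_s$ for $s \in \Gamma$ form a simple system for the image of $W_\Gamma$ in $W$. So $\sharp W/\sharp W_\Gamma$ is also the number of $w \in W$ with $\Gamma(w) \supseteq \Gamma$. There is a relation $\sum_s m_s \alpha_s=0$ with all $m_s>0$, so $\Gamma(w) \neq S_\aff$ for every $w$. The character $\chi_{S_\aff}$ does not occur in $M_\zeta$ either. The first statement now follows by descending induction on $\Gamma$.

For the second, let $\emptyset \neq \Gamma \neq S_\aff$. The relation above is the only one among the $\alpha_s$. So there is a regular vector $v \in X \otimes \mathbb R$ with $\<\alpha_s, v\><0$ exactly for $s \in \Gamma$. If $w v$ is dominant, then $\Gamma(w)=\Gamma$.
\end{proof}

\end{document}
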